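\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\asc}{asc}
\DeclareMathOperator{\rk}{rk}

\title[]{Twisting of Heegaard tori in lens spaces and the Berge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a knot of genus $g$ in $S^3$ with an integral lens space surgery of slope $p\ge 2g+16g^{2/3}$ is a Berge knot. This was known for $p\ge 4g-1$, while every lens space surgery has $p\ge 2g$. Consequently the Berge conjecture holds for all knots of bridge number $n$ and genus at least $108n^3$. In the corresponding homology classes of lens spaces, we also prove the conjecture of Baker, Grigsby and Hedden that knot Floer homology characterizes the knots of grid number one.
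\end{abstract}

\maketitle

\section{Introduction}

A knot $K'\subset S^3$ is \emph{doubly primitive} if it lies on a genus two Heegaard surface and is primitive in both handlebodies. Berge \cite{Berge} observed that surgery on such a knot along the surface slope is a lens space $L$, and that the core $K\subset L$ of the surgery torus is \emph{simple}. In the language of Baker, Grigsby and Hedden \cite{BGH}, $K$ has \emph{grid number one}. Conversely, if $K$ has grid number one then $K'$ is doubly primitive.

\begin{conjecture}[Berge]\label{conj:berge}
A knot in a lens space with an integral surgery to $S^3$ has grid number one.
\end{conjecture}

Let $p=|H_1(L)|$ and let $g$ be the genus of $K'$. Hedden \cite{Hedden} and Rasmussen \cite{Ras} showed that $\rk\widehat{HFK}(L,K)=p$ when $p\ge 2g$. Greene \cite{Greene1} showed that $p-2g$ is always at least a positive multiple of $\sqrt p$. Conjecture~\ref{conj:berge} would therefore follow from the next statement, which motivated the grid diagrams of \cite{BGH}.

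\begin{conjecture}[\cite{BGH}]\label{conj:bgh}
If $K\subset L$ satisfies $\rk\widehat{HFK}(L,K)=p$, then $K$ has grid number one.
\end{conjecture}

Greene's work also determines the lens spaces and homology classes that occur in Conjecture~\ref{conj:berge}. Much less is known about the knots. The conjecture holds when $K'$ is not hyperbolic, when it has tunnel number one \cite{LMP}, and when $g\le 5$ \cite{SS}. For arbitrary knots there is Baker's theorem \cite{Baker}, which establishes it when $p\ge 4g-1$, that is, when $p-2g$ is at least about $p/2$. Our main theorem reduces this to a lower order term.

\begin{theorem}\label{thm:main}
Let $K'\subset S^3$ be a knot of genus $g$ on which surgery with integer slope $p>0$ yields a lens space $L$. If
\[ p-2g\ \ge\ 6\,p^{2/3},\]
then the dual knot $K\subset L$ has grid number one. In particular, $K'$ is doubly primitive.
\end{theorem}

\begin{corollary}\label{cor:genus}
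The Berge conjecture holds for all slopes $p\ge 2g+16g^{2/3}$.
\end{corollary}

The hypothesis on the slope is automatic once the genus is large compared with the bridge number.

\begin{corollary}\label{cor:bridge}
Let $K'\subset S^3$ have bridge number $n$ and genus at least $108n^3$. If $K'$ has a lens space surgery, then $K'$ is doubly primitive.
\end{corollary}

The proof also settles Conjecture~\ref{conj:bgh} in the same homology classes. The genus of a knot that generates $H_1(L)$ is defined in Section~\ref{sec:comb}.

\begin{theorem}\label{thm:floer}
Let $B\subset L$ be a knot of grid number one with an integral surgery to $S^3$, and suppose that $p-2g(B)\ge 6p^{2/3}$. Then every knot $K$ homologous to $B$ with $\rk\widehat{HFK}(L,K)=p$ is isotopic to $B$.
\end{theorem}

For example, take a $w$--strand braid in a solid torus that has a solid torus surgery, and add $N$ full twists. Then $p\sim Nw^2$ and $p-2g\sim Nw$. Our hypothesis holds for all large $N$, whereas Baker's fails for large $N$ as soon as $w\ge3$.

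\begin{remark}
We do not prove Conjecture~\ref{conj:berge} in full. It remains open when $p-2g$ lies between Greene's bound and $6p^{2/3}$. This is where the Berge knots on the fibers of the trefoil and the figure-eight knot are found.
\end{remark}

\subsection{Outline}
Let $F$ be a minimal genus surface spanning $K$. We look for a torus knot $J\subset L$ that meets $F$ in few points, and then study $K$ in the complement of $J$. Section~\ref{sec:comb} attaches a cohomology class to each Heegaard torus, using only its intersection with $F$, and states four propositions.
\begin{itemize}
\item Proposition~\ref{prop:slope} finds a slope $s$ about which the two meridians of $L$ differ by many twists.
\item Proposition~\ref{prop:twist} shows that these twists must be paid for by the genus of $F$, unless some knot $J$ of slope $s$ meets $F$ rarely.
\item Proposition~\ref{prop:unknot} shows that such a $J$ becomes unknotted in $S^3$.
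\item Proposition~\ref{prop:onebridge} deduces that $K$ is one-bridge.
\end{itemize}
Section~\ref{sec:back} collects background, and Section~\ref{sec:proof} contains the proofs.

The main new ingredient is Proposition~\ref{prop:twist}, whose bound does not depend on the bridge number of $K$. Its proof counts saddles along a sweepout, as in \cite{BS}, and sets aside regions of parallelism, as in \cite{LP}. The intervals of Section~\ref{sec:comb} are slices of the dual ball of an intersection norm; compare \cite{CD}. Lemma~\ref{lem:twice} adapts to annuli an argument for spheres due to Hoffman \cite{Hoffman} and to Lee, Oh and Teragaito \cite{LOT}.

\section{Combinatorial Description of the Twisting}\label{sec:comb}

Throughout, $L$ is a lens space of order $p$, with meridians $\alpha,\beta$ on its Heegaard torus, and $K\subset L$ is a knot that generates $H_1(L)$. The exterior of $K$ is irreducible and has first homology $\Z$. It contains a nonseparating orientable surface with one boundary component, which runs $p$ times along $K$. Let $F$ be such a surface of minimal genus $g=g(K)$, and put
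\[\delta=p-2g .\]
For a curve or path $c\subset L-K$ transverse to $F$, let $|c|$ be the number of points of $c\cap F$. We call $K$ \emph{one-bridge} if some Heegaard torus cuts it into two boundary parallel arcs. Knots that lie on a Heegaard torus are one-bridge.

\subsection{Marked tori}
Fix an oriented slope $s\ne\alpha,\beta$ on the Heegaard torus, and put
\[a=\Delta(s,\alpha),\qquad b=\Delta(s,\beta).\]
An \emph{$s$--knot} is a knot $J\subset L-K$ that is isotopic in $L$ to the curve of slope $s$. The isotopy may cross $K$. Put
\[ m=\min\{\,|J| : J \text{ is an $s$--knot}\,\}.\]

\begin{definition}
A \emph{marked torus} is an embedded torus $S\subset L$, transverse to $K$ and $F$, with an oriented slope, again called $s$, whose curves are $s$--knots.
\end{definition}

The classes $\theta\in H^1(S;\R)$ with $\theta(s)=m$ form an affine line. We give it the metric $|\theta-\theta'|=|(\theta-\theta')(c)|$, where $c\cdot s=\pm1$. Every $\theta$ on this line satisfies
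\begin{equation}\label{eq:vertical}
|\theta(c)|\le |c|\quad\text{for all closed multicurves $c\subset S-K$ with } c\cdot s=0 .
\end{equation}
Indeed, $c$ is homologous to $xs$ for some $x\in\Z$, so its oriented resolution contains at least $|x|$ disjoint $s$--knots.

If $c\cdot s\neq0$, let $\theta_c$ be the point of the line with $\theta_c(c)=0$. The condition $|\theta(c)|\le|c|$ defines the interval with center $\theta_c$ and radius $|c|/|c\cdot s|$. Any two such intervals meet, by \eqref{eq:vertical} applied to $(c'\cdot s)c-(c\cdot s)c'$. Hence
\[ I(S)=\{\theta : \theta(s)=m,\ |\theta(c)|\le |c| \text{ for all closed curves } c\subset S-K\}\]
is a nonempty compact interval.

\begin{definition}
The \emph{twisting class} $\theta(S)$ is the midpoint of $I(S)$.
\end{definition}

By construction,
\begin{equation}\label{eq:pin}
|\theta(S)-\theta_c|\le |c|\quad\text{whenever } c\cdot s\ne0 .
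\end{equation}
Let $\cD\subset S$ be a union of disjoint disks whose boundaries miss $K$. Using only curves that avoid $\cD$, we get an interval $I(S,\cD)\supset I(S)$, with midpoint $\theta(S,\cD)$.

\begin{lemma}\label{lem:disks}
$|\theta(S)-\theta(S,\cD)|\le\frac12|\partial\cD|$.
\end{lemma}

In particular, if two marked tori meet $F\cup K$ in the same pattern outside $\cD$, their twisting classes differ by at most $|\partial\cD|$.

\subsection{The four propositions}

\begin{proposition}\label{prop:slope}
If $K$ has an integral surgery to $S^3$ and $\delta\ge6p^{2/3}$, then there is a slope $s\ne\alpha,\beta$ with $ab\le\delta/72$.
\end{proposition}

Following the twisting class from one core of $L$ to the other gives the next inequality, for every slope $s\neq\alpha,\beta$.

\begin{proposition}\label{prop:twist}
If $\delta>0$ and $K$ is not one-bridge, then
\[ m\left(\frac{p}{ab}-4\right)\le 40\,(2g-1).\]
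\end{proposition}

For the last two statements, suppose that $K$ has an integral surgery to an integer homology sphere $Y$, with dual knot $K'\subset Y$. Let $J$ be an $s$--knot with $|J|=m$, and let $w$ be the absolute value of the linking number of $J$ and $K'$ in $Y$.

\begin{proposition}\label{prop:unknot}
If $m+ab<\delta$, then $w>0$, the knot $J$ bounds a disk in $Y$ meeting $K'$ in exactly $w$ points, and $w(\delta-m)\le p+ab$.
\end{proposition}

\begin{proposition}\label{prop:onebridge}
If $m+ab<\delta$ and $w^2+ab<p$, then $K$ is one-bridge.
\end{proposition}

\section{Background on Lens Space Surgeries and Thin Position}\label{sec:back}

\subsection{Floer homology}
A one-bridge knot with $\rk\widehat{HFK}(L,K)=p$ has grid number one, and there is only one knot of grid number one in each homology class \cite{Hedden}. A knot with $\rk\widehat{HFK}(L,K)=p$ minimizes genus in its homology class \cite{NW}.

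Suppose that $L$ is $p$--surgery on $K'\subset S^3$. By \cite{Greene1,Greene2}, the lattice of a linear plumbing bounded by $L$, with weights $a_1,\dots,a_r\ge2$, is the orthogonal complement of a vector $\sigma=(\sigma_0,\dots,\sigma_r)\in\Z^{r+1}$ with $0\le\sigma_0\le\dots\le\sigma_r$ and
\begin{equation}\label{eq:change}
 p=\sum\sigma_i^2,\qquad \delta=\sum\sigma_i .
\end{equation}
Moreover, the torsion coefficients $t_i$ of the Alexander polynomial of $K'$ satisfy
\begin{equation}\label{eq:torsion}
8t_i\le\sum_j (c_j^2-1)
\end{equation}
whenever all the $c_j$ are odd, $|i|\le p/2$, and $2i\equiv p-\sum c_j\sigma_j \pmod{2p}$.

\subsection{Dehn filling}
We use the following results. The Thurston norm is denoted $x$.

\begin{theorem}[{Baker--Taylor \cite[Lemma 1.1, \S2.3, Theorem 3.1]{BT}}]\label{thm:BT}
Let $N$ be irreducible and $\partial$--irreducible, with toral boundary. Let $X$ be an irreducible, $\partial$--irreducible filling of one component along a slope $\mu$, with core $K$ and $\partial X\ne\emptyset$. If $z\in H_2(N,\partial N)$ is the restriction of $\hat z\in H_2(X,\partial X)$, then
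\[x(z)\ge x(\hat z)+|K\cdot\hat z|.\]
Equality holds if $N$ contains an incompressible orientable surface $Q$ that meets the filled torus in a single curve $\lambda$, with $0\le-\chi(Q)<\Delta(\lambda,\mu)$.
\end{theorem}

In \cite{BT} it is also required that $Q$ have no multi-$\partial$-compressing disk. This is automatic for a single curve $\lambda$, since such a disk would join the two sides of $Q$ along an arc of $Q$.

\begin{theorem}[Gabai \cite{Gabai2}]\label{thm:gabai}
Let $K$ be a knot in a solid torus, not contained in a ball. If a nontrivial surgery on $K$ yields $(S^1\times D^2)\#Y$ with $Y$ an integer homology sphere, then $K$ is a $0$-- or $1$--bridge braid.
\end{theorem}

\begin{theorem}[Baker--Motegi \cite{BM}]\label{thm:BM}
Let $K'_j\subset S^3$ be obtained from $K'$ by $j$ twists along an unknot $J$ that links $K'$ at least twice. If $K'_j$ and the mirror of $K'_{-j}$ have positive lens space surgeries for all large $j$, then $J$ is a braid axis for $K'$.
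\end{theorem}

This is proved in \cite{BM} for tight fibered knots, a class that contains all knots with positive lens space surgeries.

\begin{theorem}[{\cite[Cyclic Surgery Theorem and Theorem 2.0.3]{CGLS}}]\label{thm:CGLS}
Let $Z$ be irreducible with torus boundary. Suppose that $Z(\mu)$ is a lens space, that $Z(\lambda)$ contains a nonseparating sphere, and that $\Delta(\lambda,\mu)\ge2$. Then $Z(\lambda)=S^1\times S^2$ and $Z$ is Seifert fibered.
\end{theorem}

Indeed, $\lambda$ is a boundary slope. The only alternative of Theorem 2.0.3 compatible with the hypotheses is that $Z$ fibers with planar fiber of slope $\lambda$. Both fillings are then cyclic.

\begin{theorem}[Gordon \cite{Gordon}]\label{thm:gordon}
A system of arcs in a handlebody is boundary parallel if the exterior of every subsystem is a handlebody.
\end{theorem}

\subsection{Scharlemann disks}
Let $Q$ be an oriented surface whose boundary runs $\nu$ times along $K$, always in the direction of $K$. Let $S$ be a separating surface that meets $K$ in points $x_0,\dots,x_{t-1}$, in this order, with $t\ge2$. \emph{Arc $i$} of $K$ runs from $x_i$ to $x_{i+1}$, where $x_t=x_0$. Assume that all arcs and circles of $Q\cap S$ are essential in $Q$, and that all arcs end on $K$.

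The arcs are called \emph{edges}, the components of $Q$ cut along $S$ are \emph{faces}, and the arcs in which faces meet $K$ are \emph{corners}. An edge joins two points of $K\cap S$ of opposite sign. Traversing the boundary of a face $f$, let $\asc(f)$ count the \emph{ascents}: the passages along an edge from a corner on arc $i$ to a corner on arc $j>i$. A disk face without ascents is a \emph{Scharlemann disk}. All its corners lie on one arc, and their number, its \emph{length}, is at least two. The next identity is a form of a familiar count; compare \cite{DH,HM}.

\begin{lemma}\label{lem:count}
$\sum_f\big(\chi(f)-\asc(f)\big)=\chi(Q)+\nu$.
\end{lemma}

\begin{proof}
If there are $E$ edges, then $\sum\chi(f)=\chi(Q)+E$. The two sides of an edge joining $x_i$ and $x_j$ lead from arc $i-1$ to arc $j$, and from arc $j-1$ to arc $i$. If $i,j\neq0$, exactly one side is an ascent. For the $\nu$ edges at $x_0$, neither is.
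\end{proof}

\subsection{Thin position}
By a \emph{piece} we mean a solid torus or a product $T^2\times[0,1]$, with a distinguished boundary component $\partial_+W$. The other component, if there is one, is $\partial_-W$. A tangle in $W$ is \emph{trivial} if it consists of vertical arcs, and of bridge arcs that are simultaneously parallel into $\partial_+W$.

\begin{lemma}\label{lem:thin}
Suppose that $\delta>0$ and that $K$ is not one-bridge. Then there are disjoint Heegaard tori that cut $L$ into pieces meeting $K$ in trivial tangles, and that meet $F$ only in arcs and circles essential in $F$.
\end{lemma}

\begin{proof}
First, no sphere $S\subset L$ meets the exterior of $K$ in an essential surface. Otherwise Lemma~\ref{lem:count} gives at least $\delta+1\ge2$ Scharlemann disks in $F$. One of length $\ell$ yields a lens space summand of $L$ of order $\ell$. So $\ell=p$, and the disk uses every corner on its arc. Two such disks therefore lie on different arcs and yield a summand of order $p^2$, which is impossible.

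Apply the thinning of Taylor and Tomova \cite[Theorems 6.17 and 7.6]{TT} to a genus one bridge surface for $K$. It produces a multiple bridge surface whose components have genus at most one. The thin levels are essential in the exterior of $K$. Each thick level is strongly irreducible and unperturbed in the complement of the thin levels, and is not parallel to a thin level in $(L,K)$. By the first paragraph the thin levels are tori, and hence so are the thick levels. So the levels cut $L$ into pieces containing trivial tangles, and they are Heegaard tori. Since $K$ is not a core, every piece contains a bridge arc.

Isotope $F$ to meet the thin levels essentially. For a thick level we use Gabai's argument \cite{Gabai1}. Sweep the level from the minima below it to the maxima above it. Call a position \emph{high} (\emph{low}) if a component of its intersection with $F$ bounds a compressing disk or bridge disk above (below) it. The first positions are low and the last are high. Components on one level, or on the two sides of one critical level, can be made disjoint away from $K$.

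If one of two such components were high and the other low, the level would be weakly reducible, or it would be perturbed, or $K$ would be one-bridge, according as they share $0$, $1$ or $2$ endpoints. So some regular position is neither high nor low. There, every component inessential in $F$ is a circle that is trivial in the punctured level, and we remove these by an isotopy.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first deduce the results of the introduction from the four propositions, and then prove the propositions.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:floer}]
In Theorem~\ref{thm:main} we have $\rk\widehat{HFK}(L,K)=p$ by \cite{Hedden,Ras}. In Theorem~\ref{thm:floer}, $g(K)=g(B)$ by \cite{NW}. There $K$ has an integral surgery to a homology sphere, since this property depends only on the homology class. In both cases it suffices to show that $K$ is one-bridge. Suppose that it is not.

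Proposition~\ref{prop:slope}, applied to $K$ or to $B$, gives a slope with $ab\le\delta/72\le p/72$. Proposition~\ref{prop:twist} then gives $m\le 50\,ab$. Thus $m+ab<\delta$ and $\delta-m>0.3\,\delta$. By Proposition~\ref{prop:unknot}, $w\le4p/\delta<p^{1/3}$. Hence $w^2+ab<\delta/6+\delta/72<p$, and Proposition~\ref{prop:onebridge} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:genus} and~\ref{cor:bridge}]
If $p\ge4g-1$, Corollary~\ref{cor:genus} is Baker's theorem. Otherwise $6p^{2/3}<16g^{2/3}$, and Theorem~\ref{thm:main} applies.

In Corollary~\ref{cor:bridge} we may assume that $K'$ is not a torus knot. The slope is then an integer \cite{CGLS}, and it is positive after mirroring. We claim that $\sigma_r\le n$. This is clear if $\sigma_r\le2$. Otherwise $g\ge\sigma_r$ by \eqref{eq:change}, and \eqref{eq:torsion} with $c=(1,\dots,1,3)$ gives $t_{g-\sigma_r}\le1$. The $t_i$ are nonincreasing for $i\geq 0$ and $t_{g-1}=1$, so $t_{g-\sigma_r}=\dots=t_{g-1}$.

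The coefficients of the Alexander polynomial are the second differences of the $t_i$. So two consecutive exponents of this polynomial differ by at least $\sigma_r-1$. For an L-space knot such a gap is less than the bridge number \cite{JMZ}, which proves the claim. Now $p\le n\delta$ by \eqref{eq:change}, and $p>2g\ge216n^3$. Hence $\delta\ge6p^{2/3}$.
\end{proof}

\subsection{The slope $s$ and the proof of Proposition~\ref{prop:slope}}

\begin{proof}[Proof of Proposition~\ref{prop:slope}]
By \eqref{eq:change} and the Cauchy--Schwarz inequality, $r+1\ge\delta^2/p\ge36p^{1/3}$. The plumbing gives classes $s_0=\alpha,s_1,\dots,s_{r+1}=\beta$ on the Heegaard torus with $s_i\cdot s_{i+1}=1$ and $s_{i-1}+s_{i+1}=a_is_i$. Put $d_i=s_{i+1}-s_i$ for $0\le i\le r$. These classes are primitive, and $d_i-d_{i-1}=(a_i-2)s_i$. The numbers $y_i=\alpha\cdot d_i$ and $z_i=\beta\cdot d_i$ are positive, and
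\[ \alpha\cdot s_i=\sum_{j<i}y_j,\qquad s_i\cdot\beta=\sum_{j\ge i}z_j,\qquad p=y_i\,(s_i\cdot\beta)+z_i\,(\alpha\cdot s_i).\]

Divide $d_0,\dots,d_r$ into maximal runs of equal classes, of lengths $R_1,R_2,\dots$. A run of length $R$ beginning at $d_i$ has $R\,y_iz_i\le p$. From the $j$th run to the next, $y_i$ is multiplied by at least $R_j+1$. It follows that $\prod(R_j+1)\le2p$.

Put $\rho=(r+1)/3$, so that $(\rho+1)^3>2p$. The function $R/\log(R+1)$ is increasing. If every $R_j$ were less than $\rho$, we would have
\[3\rho=\sum R_j\le\frac{\rho\,\log 2p}{\log(\rho+1)}<3\rho .\]
So some run has length at least $\delta^2/(3p)$. Its class $s$ satisfies $ab\le3p^2/\delta^2\le\delta/72$.
\end{proof}

\subsection{Sweepouts and the proof of Proposition~\ref{prop:twist}}

\begin{proof}[Proof of Lemma~\ref{lem:disks}]
Represent $\theta\in I(S,\cD)$ by a closed $1$--form, and put $G(\gamma)=\int_\gamma\theta-|\gamma|$ for a path $\gamma$. Let $c$ be a closed curve with $k=|c\cdot s|>0$, based outside $\cD$. Lift $c^n$ to the infinite cyclic cover of $S$ to which $s$ lifts. By \eqref{eq:vertical}, loops in this cover have $G\le0$. The lifted path meets at most $nk+O(1)$ lifts of each disk.

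Travel along the path. On first reaching a lift of a disk $D$, delete the subpath $\gamma$ up to the last exit from that lift. Replace it by an arc $\eta$ of the boundary with $|\eta|\le\frac12|\partial D|$. Since $G(\gamma\eta^{-1})\le0$, we have $G(\gamma)\le G(\eta)+|\partial D|$.

The resulting path projects to a closed curve that can be pushed off $\cD$, so it has $G\le0$. Dividing by $n$ and letting $n\to\infty$ gives $G(c)\le k|\partial\cD|$. As this holds for every $c$, the class $\theta$ lies within $|\partial\cD|$ of $I(S)$. Each endpoint of the interval thus moves outward by at most $|\partial\cD|$.
\end{proof}

Now fix tori as in Lemma~\ref{lem:thin}, and cut $F$ along them into faces. If $f$ has $c(f)$ corners, put
\[\ind(f)=\tfrac12c(f)-\chi(f).\]
Then $\ind(f)\ge0$ and $\sum\ind(f)=2g-1$. Moreover $c(f)\le6\ind(f)$ unless $f$ is a \emph{bigon}, that is, a disk with two corners.

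Let $W$ be a piece, let $T=\partial_+W$, and let $\ind(W)$ be the total index of the faces in $W$. Let $\phi\in H^1(W;\R)$ be the class with $\phi(s)=m$ that restricts to $\theta(\partial_-W)$ if $W$ is a product.

\begin{lemma}\label{lem:piece}
If $W$ is a product, then $|\theta(T)-\phi|\le40\ind(W)$. If $W$ is a solid torus, then $|\theta(T)-\phi|\le40\ind(W)+2m$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
The classes $\phi$ of the two solid tori are $\theta_\alpha$ and $\theta_\beta$, and $|\theta_\alpha-\theta_\beta|=mp/(ab)$. Summing Lemma~\ref{lem:piece} over all pieces gives $mp/(ab)\le40(2g-1)+4m$.
\end{proof}

A sweepout of $W$ has a saddle in every bigon that joins bridge arcs, and the number of these bigons is not bounded by the index. To prove Lemma~\ref{lem:piece} we treat them separately.

\subsubsection{Walls, pockets and chambers}
Let $\cB\subset W$ be a regular neighborhood of the bridge arcs and of the bigons with corners on them. It is an interval bundle with horizontal boundary in $T$, and it meets $F\cup K$ in a union of fibers. Any finite set of fibers can be moved within $\cB$ to parallel copies of bridge arcs. Together with the vertical arcs of $K$, it therefore forms a trivial tangle.

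The frontier of $\cB$ consists of annuli. Let $e(A)$ be the number of fibers in which such an annulus $A$ meets $F$. Both circles $c\subset\partial A$ have $|c|=e(A)$. These fibers correspond to corners of faces that are not bigons, so
\begin{equation}\label{eq:e}
e:=\sum e(A)\le6\ind(W).
\end{equation}
If one of these circles is a meridian of a solid torus $W$, then Lemma~\ref{lem:piece} follows from \eqref{eq:pin}. Assume from now on that none is. Each $A$ is then of one of three types.
\begin{enumerate}
\item Both circles are essential in $T$. Then $A$ is incompressible and boundary parallel. We call it a \emph{wall}.
\item The circles bound disjoint disks in $T$. With $A$, these disks bound a ball, which we call a \emph{tube}. Its core is isotopic to a fiber of $A$.
\item The circles bound disks $D_1\subset D_2$. Then $A\cup(D_2-D_1)$ bounds the exterior of a knot with meridian $\partial D_1$, and this knot is tied locally in a fiber of $A$. Since the fiber is a trivial arc, the region is a parallelism between $A$ and $D_2-D_1$. We call it a \emph{sleeve}.
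\end{enumerate}
Tubes and sleeves meet $T$ inside disks. Hence they miss the walls, and any two are disjoint or nested. We call the maximal ones \emph{pockets}.

The walls cut $W$ into \emph{chambers}. These are solid tori, except for one product chamber containing $\partial_-W$ when $W$ is a product. For a chamber $U$, put $S_U=\partial U-\partial_-W$. This is a marked torus if the walls have slope $s$, or if $U$ is obtained from $W$ by removing parallelisms.

Let $U^\circ$ be $U$ minus its pockets, and let $e_U$ be the sum of $e(A)$ over the frontiers of these pockets. Since $U^\circ$ is connected, it is either a component of $\cB$ or disjoint from the interior of $\cB$. In the first case we call $U$ a \emph{bundle chamber}. In the second, let $\ind(U)$ be the total index of the faces in $U^\circ$.

\begin{lemma}\label{lem:bundle}
A bundle chamber $U$ is an interval bundle over an annulus or a M\"obius band, whose vertical boundary consists of walls. If the walls have slope $s$, then $|\theta(S_U)-\phi|\le e_U$.
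\end{lemma}

\begin{proof}
Suppose that one of the pockets of $U$ is a sleeve. Then $U^\circ\cap T$ has two homeomorphic components, one of which lies in $D_1$. So $U^\circ$ is adjacent to no wall, and $U=W$. But then the other component has genus one, a contradiction.

All the pockets are therefore tubes, and the bundle structure extends over them. The horizontal boundary $U\cap T$ is not all of $T$, since $W$ is not a twisted bundle over the Klein bottle. So it consists of annuli, which proves the first claim.

Reflection in the fibers is an orientation reversing involution of $S_U$. It fixes the slope of the walls and reverses the meridian of $U$. It preserves the intersection with $F\cup K$ outside the ends $\cD$ of the tubes. If the walls have slope $s$, it therefore fixes the midpoint $\theta(S_U,\cD)$. So this class vanishes on the meridian, and it equals $\phi$. Since $|\partial\cD|=2e_U$, Lemma~\ref{lem:disks} finishes the proof.
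\end{proof}

\begin{lemma}\label{lem:guts}
If $U$ is not a bundle chamber and $S_U$ is marked, then
\[|\theta(S_U)-\phi|\le4\ind(U)+3e_U.\]
\end{lemma}

\begin{proof}
Remove the sleeve pockets from $U$, and collapse each tube pocket to its core. Treat these cores like arcs of $K$, so that curves must avoid them. By Lemma~\ref{lem:disks}, these operations change $\theta(S_U)$ by at most $e_U$.

The cores and the vertical arcs of $K$ form a trivial tangle in $W$. Those in $U$ form a trivial tangle in $U$. For the product chamber this holds because only parallelisms have been removed from $W$. For a solid torus chamber, the exterior in $U$ of any set of cores is cut from a compression body by incompressible annuli. It is thus a handlebody, and Theorem~\ref{thm:gordon} applies.

Sweep out $U$ by tori, starting at $S_U$, so that each core has one maximum and the other arcs are monotone. All these tori are marked. Put the faces in Morse position, so that at the top of a core each incident face has a local maximum. Just below such a point, the two punctures and their edges lie in a disk whose boundary misses $F$. The contents of such a disk do not affect the interval $I$, since curves can avoid the disk at no cost. Hence $\theta$ does not change at the top of a core, or at a center. At a saddle it changes by at most $4$, by Lemma~\ref{lem:disks}.

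Call a saddle \emph{inessential} if one of the level curves that meet there is a circle $c$ bounding a disk in its face. If $c$ is a meridian of $U$, then $\theta=\phi$ at that level by \eqref{eq:pin}, and we stop the sweep. Otherwise $c$ bounds a disk $D$ in the level torus. We claim that $\theta$ does not change. The saddle is a band move with an end on $c$, and there are three cases.
\begin{itemize}
\item The band lies in $D$. Then the change occurs in a disk whose boundary misses $F$.
\item The band lies outside $D$ and joins $c$ to another curve. Apart from the contents of $D$, the move is an isotopy of that curve across $D$.
\item The band lies outside $D$ and joins $c$ to itself, so that it forms an annulus with $D$. If this annulus is inessential, we argue as in the first case. If it is essential, a parallel curve $c'$ misses $F$ before and after the move. Either $c'\cdot s\ne0$ and $\theta=\theta_{c'}$ on both sides, or $m=0$, in which case every twisting class is zero.
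\end{itemize}

Consider a face $f$ with $c_1$ corners on cores and $c_2$ corners on vertical arcs. Its other corners now lie in $S_U$. The index formula gives
\[\#\text{saddles}-\#\text{centers}=\tfrac12(c_1+c_2)-\chi(f)+\tfrac12c_1\le\ind(f)+\tfrac12c_1 .\]
If $f$ is a disk with level boundary, all its saddles are inessential. Otherwise, consider the union of the disks in $f$ bounded by regular level circles. It contains every center. Each of its components contains one more center than saddles, and has a further inessential saddle on its frontier. These frontier saddles are distinct for distinct components. So there are at least as many inessential saddles as centers.

In all, there are at most $\ind(U)+\frac12e_U$ essential saddles. The sweep ends at $\partial_-W$, or at a torus with a meridian that misses $F$. In both cases it ends with $\theta=\phi$.
\end{proof}

\subsubsection{Assembling the chambers}

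\begin{proof}[Proof of Lemma~\ref{lem:piece}]
If there are no walls, apply Lemma~\ref{lem:guts} to $U=W$ and use \eqref{eq:e}.

Suppose next that the walls have slope $s'\ne\pm s$. Choose a chamber $U$ that is obtained from $W$ by removing parallelisms, and a wall $A\subset S_U$. By \eqref{eq:pin}, both $\theta(T)$ and $\theta(S_U)$ lie within $e(A)$ of $\theta_{s'}$. If $U$ is not a bundle chamber, Lemma~\ref{lem:guts} gives $|\theta(T)-\phi|\le4\ind(W)+3e$. If it is, then $W$ is a solid torus around which $s'$ winds at most twice. So $|\theta_{s'}-\phi|\le|\phi(s')|\le2m$, and $|\theta(T)-\phi|\le e+2m$.

Finally, suppose that the walls have slope $s$. On each boundary circle $c$ of a wall choose a \emph{gate}, a point off $F$. On any of the tori $S=T$ or $S=S_U$, let $\cG$ consist of thin disks around these circles, interrupted at the gates. The disk around $c$ has boundary meeting $F$ in $2|c|$ points.

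Represent $\phi$ by a closed form on $W$. The circles cut $S$ into annuli. For such an annulus $C$, with a chosen direction of crossing, let $I(C)$ be the set of $\tau\in\R$ such that
\[\Big|\tau+\int_\gamma\phi\Big|\le|\gamma|\quad\text{for all paths $\gamma\subset C-K$ from the first gate to the second.}\]
By \eqref{eq:vertical} this is a nonempty compact interval. Reversing the direction replaces it by its negative.

A closed curve that avoids $\cG$ is a concatenation of paths between gates. By \eqref{eq:vertical}, deleting a subloop $c$ with $c\cdot s=0$ only strengthens the condition that the curve imposes. So it suffices to consider curves that cross all the annuli in one direction. Therefore $I(S,\cG)-\phi$ is the sum of the intervals $I(C)$, and $\theta(S,\cG)-\phi$ is the sum of their midpoints.

Each annulus of $T$ lies in one $S_U$. Each wall lies in two, which cross it in opposite directions. Hence, as real numbers,
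\[\theta(T,\cG)-\phi=\sum_U\big(\theta(S_U,\cG)-\phi\big).\]
By Lemma~\ref{lem:disks}, dropping $\cG$ from every term costs at most $6e(A)$ for each wall $A$. Lemmas~\ref{lem:bundle} and~\ref{lem:guts} and \eqref{eq:e} now give
\[|\theta(T)-\phi|\le4\ind(W)+6e\le40\ind(W).\qedhere\]
\end{proof}

\subsection{The Thurston norm and the proof of Proposition~\ref{prop:unknot}}

Let $X$ be the exterior of $J$ in $L$. It is Seifert fibered over the disk, with fiber slope $s$ and fibers of orders $a$ and $b$. Let $N$ be the exterior of $K\cup J$, which is also the exterior of $K'\cup J$ in $Y$. Orient $Y$ so that $L$ is $+p$ surgery on $K'$.

The slope $s$ on $\partial X$ is an integer framing $k$ of $J\subset Y$. The filling $X(s)$ is a connected sum of lens spaces of orders $a$ and $b$. Computing its homology from the linking matrix gives
\begin{equation}\label{eq:framing}
|pk-w^2|=ab .
\end{equation}

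\begin{proof}[Proof of Proposition~\ref{prop:unknot}]
Since $0<a<p$, the knot $J$ is nontrivial in $H_1(L)$. So $w>0$, and $N$ is irreducible and $\partial$--irreducible. Let $\Phi,\Sigma\in H_2(N,\partial N)$ be the classes of punctured Seifert surfaces of $K'$ and $J$, oriented so that the linking number is $w$. Then $x(\Phi)\le2g-1+m<p$.

The class $z=p\Sigma-w\Phi$ is the restriction of a class $\hat z\in H_2(X,\partial X)$ with $|K\cdot\hat z|=w$, whose boundary runs $p$ times along $J$. By \eqref{eq:framing}, $\hat z$ is represented by a horizontal surface of degree $ab$. This surface has Euler characteristic $a+b-ab$.

We claim that $x(z)\le ab+w$. Let $Q\subset N$ be an incompressible norm minimizing surface for $\Phi$, whose boundary is one curve on the torus around $K$ and $w$ meridians of $J$. Since $X$ may be a solid torus, we drill out one more meridian of $J$, disjoint from $Q$, to obtain $N'\subset X'$. These manifolds come from $N$ and $X$ by attaching the product of a pair of pants and a circle. They are irreducible and $\partial$--irreducible.

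Let $z'$ and $\hat z'$ be the restrictions of $z$ and $\hat z$. The drilled curve meets $z$ algebraically $p$ times. Apply the inequality of Theorem~\ref{thm:BT} to the filling $N$ of $N'$, and the equality to the filling $X'$. This gives
\[x(z)+p\le x(z')=x(\hat z')+w\le(ab-a-b+p)+w,\]
which proves the claim. By the triangle inequality,
\begin{equation}\label{eq:norm}
p\,x(\Sigma)\le w(2g-1+m)+ab+w=pw-w(\delta-m)+ab<pw .
\end{equation}

Choose a norm minimizing surface for $\Sigma$, without closed components, whose boundary is one longitude of $J$ and $w$ coherent meridians of $K'$. It is connected, since no positive number of these meridians bounds in $N$. By \eqref{eq:norm} it is planar and $x(\Sigma)=w-1$. It caps off to the required disk in $Y$. Substituting $x(\Sigma)=w-1$ in \eqref{eq:norm} gives $w(\delta-m)\le p+ab$.
\end{proof}

\subsection{Annuli and the proof of Proposition~\ref{prop:onebridge}}

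If $a=1$ or $b=1$, then $X$ is a Heegaard solid torus of $L$. By Proposition~\ref{prop:unknot} and Theorem~\ref{thm:gabai}, $K$ is a $0$-- or $1$--bridge braid in $X$, so it is one-bridge.

Assume from now on that $a,b\ge2$. Since $w^2+ab<p$, equation \eqref{eq:framing} forces $k=0$ and $w^2=ab$. Let $P\subset N$ be the planar surface found above. It is incompressible, it has $\chi(P)=1-w$, and its boundary runs $w$ times along $K$. On $\partial X$ it has slope $s$.

An annulus in $X$ with boundary slope $s$ is either boundary parallel or \emph{essential}. In the second case it cuts $X$ into two solid tori, in neither of which $s$ is a longitude, and it extends across $J$ to a Heegaard torus of $L$.

\begin{lemma}\label{lem:twice}
Some essential annulus meets $K$ exactly twice.
\end{lemma}

\begin{proof}
Let $A$ be an essential annulus that minimizes $t=|A\cap K|$. If $t=0$, one side of $A$ is a solid torus in $Y$ around which $s$ winds at least twice. The surface framing of such a curve is nonzero, contradicting $k=0$.

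Suppose that $t\ge4$. By minimality $A\cap N$ is essential, so we can place $P$ and $A$ as in Lemma~\ref{lem:count}. Given a subsurface $C\subset A$, and arcs of $K$ and disk faces attached to one side of $C$, \emph{pushing $C$ across} them means replacing $C$ by the frontier of a regular neighborhood of their union on that side. We discard closed components. Each arc removes two intersections with $K$.

\emph{Step 1: Scharlemann disks.} The edges of a Scharlemann disk do not lie in a disk of $A$, since $X$ has no lens space summand. So they separate the two components of $\partial A$.

Pushing $A$ across such a disk gives an annulus, which is boundary parallel by minimality. A Scharlemann disk of length $\ell$ on the same side, but on another arc, would lie in the parallelism. Pushing across it would cut off a region with $H_1/\langle s\rangle=\Z/\ell$. This is impossible in a solid torus with longitude $s$. So on each side of $A$, at most one arc carries Scharlemann disks. As $t\ge4$, we can number the arcs so that arcs $0$ and $t-1$ carry none.

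\emph{Step 2: a tree of faces.} Form the graph whose vertices are the faces and whose edges are dual to the edges of Scharlemann disks. If such a disk lies on arc $i$, the other side of each of its edges is an ascent from arc $i-1$ to arc $i+1$. So a component with $V$ vertices and $E$ edges contributes at most $V-E$ to the sum in Lemma~\ref{lem:count}. That sum is $1$. Hence some component is a tree of disk faces whose only ascents are those just described.

This tree contains $d\ge1$ Scharlemann disks, all on one side and hence on one arc $i$. Their boundaries are parallel in the torus obtained by tubing $A$ along arc $i$ and capping off $\partial A$. So they have a common length $\ell$, and their $n=\ell d$ edges, the \emph{tree edges}, occur around $x_i$ with period $d$.

The other $n-d+1$ disks of the tree lie on the other side of $A$. Their only ascents lead from $i-1$ to $i+1$, so all their corners lie on these two arcs. Call them \emph{two-cornered}. Each has an edge joining $x_{i-1}$ and $x_{i+2}$, and each of its edges is a tree edge or ends at one of these two points. So all their edges other than tree edges lie in a single region $C_0$ of $A$ cut along the tree edges.

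Number the tree edges cyclically by $\Z/n$, with $C_0$ between edges $0$ and $1$. For $0\le j\le d$, consider the \emph{window} $\{j-d+1,\dots,j\}$. Only $n-d$ tree edges lie outside it. So some two-cornered disk $h_j$ has all its tree edges in this window. Let $\widehat A$ be $A$ tubed along arcs $i-1$ and $i+1$, with the other points of $K$ forgotten.

\emph{Step 3: the curves $\partial h_j$ are not all isotopic in $\widehat A$.} These curves cross the tubes coherently. If two of them are isotopic, the ends of the tubes cut the annulus between them into rectangles. Then every tree edge of one cobounds a disk in $A-\{x_{i-1},x_{i+2}\}$ with a tree edge of the other.

Suppose this holds for $h_0$ and $h_d$. The disks miss $C_0$, so edges $d,\dots,n-d+1$ and the tree edges of $h_d$ are all homotopic in $A$. By Step 1, at least $d$ tree edges are not in this homotopy class. They are consecutive and lie in $\{2-d,\dots,d-1\}$, so they contain a window. The disk $h_j$ of that window has boundary not isotopic to $\partial h_d$.

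\emph{Step 4: a better annulus.} Choose $j$ so that $\partial h_j$ and $\partial h_{j+1}$ are not isotopic. Both are nonseparating in the genus two surface $\widehat A$. After compression along them, either the surface is connected and planar, or it has a planar component with nonempty boundary and a component of genus one. As $s$ bounds no disk in $X$, the planar component contains both boundary circles. So pushing $A$ across the two arcs and the two disks gives an annulus. It is boundary parallel by minimality.

Edges $j-d+1$ and $j+1$ are consecutive edges of one Scharlemann disk $f$. Let $C\supset C_0$ be the region of $A$ between them. Its closure contains all edges of $h_j$ and $h_{j+1}$. If $C$ were a disk, the push would be supported in a disk and would not change the isotopy class of $A$. So $C$ is an annulus containing one component of $\partial A$.

Let $C_1$ and $C_2$ be regular neighborhoods in $A$ of the closures of $C$ and $A-C$. Then $C_1\cap C_2$ is an annulus meeting $K$ only in $x_i$ and $x_{i+1}$. Push $C_1$ across arcs $i\pm1$, $h_j$ and $h_{j+1}$ to get an annulus $C_1'$. Push $C_2$ across arc $i$ and $f$, to the other side, to get an annulus $C_2'$.

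Either push alone makes $A$ boundary parallel. So $C_1\cup C_1'$ and $C_2\cup C_2'$ cut off solid tori in which $s$ is not a longitude. These solid tori lie on opposite sides of the embedded annulus
\[C_1'\cup(C_1\cap C_2)\cup C_2' ,\]
which is therefore essential. It meets $K$ in at most
\[(|C_1\cap K|-4)+2+(|C_2\cap K|-2)=t-2\]
points, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:onebridge}]
Let $A$ be given by Lemma~\ref{lem:twice}. Fill $X$ along $s$, and let $J^*$ be the core. Then $A$ caps off to the reducing sphere of $X(s)=L_a\#L_b$, where the subscripts give the orders. This sphere meets each of $K$ and $J^*$ twice. It meets the exterior $N(s)$ of $K$ in an annulus $A^*$, whose core is the meridian $\mu$ of $K$. The annulus $A^*$ cuts $N(s)$ into knot exteriors $Z_a$ and $Z_b$, with $Z_a(\mu)=L_a$ and $Z_b(\mu)=L_b$.

By Lemma~\ref{lem:count} there is a Scharlemann disk. Exchanging $a$ and $b$ if necessary, we may assume that it lies in $Z_a$. Its boundary crosses $\mu$ coherently at least twice. So $Z_a$ is a solid torus, around which $\mu$ winds $a$ times.

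Filling $N(s)$ along the meridian of $K'$ gives $Y\#(S^1\times S^2)$. This manifold is therefore $Z_b(\lambda)$ for a slope $\lambda$ with $\Delta(\lambda,\mu)=a$. In particular the knot in $L_b$ is not null-homologous, so $Z_b$ is irreducible. By Theorem~\ref{thm:CGLS}, $Y=S^3$ and $Z_b$ is Seifert fibered.

Every filling of $X$ at distance one from $s$ is a lens space. So $j$ twists along $J$ turn $K'$ into a knot with a lens space surgery of slope $p+jw^2$. By Theorem~\ref{thm:BM}, $J$ is a braid axis for $K'$. Thus $N(s)$ fibers over the circle, the fiber is a sphere with $w$ holes, and $J^*$ is a section.

Isotope the essential annulus $A^*$ to be transverse to the fibration \cite{Thurston}. It cuts $J^*$ into arcs $\rho_a\subset Z_a$ and $\rho_b\subset Z_b$. By sliding one endpoint around $A^*$, we arrange that each arc has total height $\frac12$ over the circle. We then homotope the arcs to be transverse to the fibers. Homotopic sections are isotopic, so the result is still $J^*$. The sphere still meets $X$ in an essential annulus. The exteriors of $\rho_a$ and $\rho_b$ are the exteriors of the two arcs of $K$ in the solid tori on its two sides. By Theorem~\ref{thm:gordon}, it suffices to show that both are handlebodies.

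A fiber meets $A^*$ in $w$ arcs. It meets $Z_a$ in $u=w/a$ meridian disks, so it meets $Z_b$ in a sphere with $u$ holes. The arc $\rho_a$ is monotone in a copy of $D^2\times[0,\frac12]$. It is thus boundary parallel, and its exterior is a handlebody. If $u=1$, the same applies to $\rho_b$.

If $u=2$, then $Z_b$ is the twisted interval bundle over the Klein bottle, and $\rho_b$ is monotone in the product of an annulus with $[0,\frac12]$. So it is either boundary parallel or isotopic to an interval fiber. In the first case its exterior would contain a Klein bottle, which is impossible inside a solid torus. In the second, its exterior is a handlebody.

Finally, suppose that $u\ge3$. The monodromy of $Z_b$ is periodic, so it is a rotation of the sphere of order $u$. Its two fixed points trace out the exceptional fibers. These are the cores of the Heegaard solid tori of $L_b$.

Close up $\rho_a$ and $\rho_b$ to loops $\gamma_a$ and $\gamma_b$, using one arc in $A^*$. Write $\deg$ for the intersection number with the fiber. Then $\deg\gamma_a+\deg\gamma_b=1$ and $\deg\mu=\pm w$. Each loop has solid torus exterior in its lens space. By the uniqueness of the Heegaard torus \cite{Bonahon}, $\gamma_b$ is isotopic in $L_b$ to an exceptional fiber, so $\deg\gamma_b\equiv\pm1\pmod w$. Since $\gamma_a$ generates $H_1(L_a)$, we have $\deg\gamma_a=ju$ with $j$ prime to $a$. Hence $ju\equiv0$ or $2\pmod{au}$. The first is impossible because $a\ge2$, and the second because $u\ge3$.
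\end{proof}

\end{document}
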